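# Finite Orbits of Subgroups of Mapping Class Groups on Character Varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** The finite orbits of an arbitrary subgroup of a mapping class group on the $SL_2(\mathbb C)$-character variety are studied. They are shown not to be Zariski dense unless the subgroup is virtually abelian. This follows from a Bogomolov-type inequality for canonical heights of pseudo-Anosov maps. The proof uses Green functions at all places, the contraction of a pseudo-Anosov map near infinity, and a cluster expansion for the length of its stable lamination.

## 1. Introduction

Let $S$ be a compact connected oriented surface with $\chi(S)<0$, possibly with boundary. Its character variety
$$X(S)=\mathrm{Hom}(\pi_1S,SL_2)/\!/SL_2$$
is an irreducible affine variety defined over $\mathbb Q$. We regard a point $x$ as a trace function on $\pi_1S$, and the mapping class group $\mathrm{Mod}(S)$ acts by $x\mapsto x\circ g$. This action is the monodromy of the isomonodromy equations. For the four-holed sphere its finite orbits correspond to algebraic solutions of Painlevé VI.

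For the full group the finite orbits are now known. They were classified by Lisovyy and Tykhyy [LT] for the four-holed sphere, by Lam, Landesman and Litt [LLL] and Bronstein and Maret [BM] in genus zero, and by Biswas, Gupta, Mj and Whang [BGMW] in positive genus. See [LL] for higher rank. These works rely on Dehn twists or on the geometry of the whole moduli space of curves. Neither is available for a general subgroup, which may consist of pseudo-Anosov maps and the identity.

This paper deals with the following question.

> Can a large subgroup $\Gamma\subset\mathrm{Mod}(S)$ have a Zariski dense set of finite orbits on $X(S)$?

Questions of this kind have been studied in complex dimension two. Cantat and Dujardin [CD] considered non-elementary automorphism groups of projective surfaces over number fields. Assuming that the group contains a parabolic element, they proved that density occurs only in Kummer examples. Dujardin and Favre [DF] treated common periodic points of two Hénon maps. Abboud [Ab] did the same on Markov surfaces, for a sequence of special parameters. These proofs compare the equilibrium measures of individual maps.

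We answer the question negatively for every $S$ and every $\Gamma$ that is not virtually abelian. Thus the dimension is arbitrary and no parabolic element is required. Instead of equilibrium measures we use one Green function for each of several conjugate pseudo-Anosov maps, and we prove that these functions are independent enough to control the Weil height.

## 2. Main Results

**Theorem 2.1.** *Let $\Gamma\subset\mathrm{Mod}(S)$ be a subgroup which is not virtually abelian. Then all finite $\Gamma$-orbits in $X(S)(\mathbb C)$ lie in one proper Zariski closed subset.*

To cover reducible subgroups we work on a subsurface. Cut $S$ along a possibly empty multicurve and let $Y$ be one of the pieces. Two boundary curves of $Y$ are *paired* if they come from the same curve of $S$. Let $T$ be the Teichmüller space of hyperbolic structures on $Y$ with geodesic boundary in which paired curves have equal lengths. Its dimension is
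$$n=3|\chi(Y)|-\#\{\text{pairs}\}.$$

Let $X$ be the Zariski closure of the image of $X(S)\to X(Y)$. The Fuchsian characters form a totally real submanifold of full dimension in $X(S)$, on which restriction to $Y$ has rank $n$. Hence $\dim X=n$. After choosing lifts to $SL_2$ we regard $T$ as a subset of $X(\mathbb R)$.

Let $\varphi,\psi$ be pseudo-Anosov maps of $Y$ with stretch factors $\mu,\lambda$ respectively. We assume that they are *independent*, that is, they have no invariant foliation in common. After passing to powers, we assume that each fixes all boundary curves and all of its own separatrices.

Let $h$ denote the logarithmic Weil height, taken on $X$ with respect to fixed trace coordinates. In §3 we choose a simple closed curve $\gamma$ and show that the canonical height
$$\hat h(x)=\lim_{N\to\infty}\lambda^{-N}h\bigl(x(\psi^N\gamma)\bigr)\qquad(x\in X(\overline{\mathbb Q}))$$
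exists. It is modelled on the heights of Silverman [Si], and it vanishes at periodic points of $\psi$.

**Theorem 2.2.** *There are $c>0$ and a proper Zariski closed subset $Z\subset X$ such that*
$$\sum_{j=0}^n\hat h(x\circ\varphi^j)\ \ge\ c\,(h(x)+1)\qquad(x\in X(\overline{\mathbb Q})\setminus Z).$$

The geometric input is a statement on Teichmüller space. Let $\nu=\lim\lambda^{-N}\psi^N\gamma$ be the unstable measured lamination of $\psi$, and let $\ell$ denote hyperbolic length.

**Theorem 2.3.**

1. *The functions $\ell_\nu,\ell_{\varphi\nu},\dots,\ell_{\varphi^{n-1}\nu}$ are local coordinates on a dense open subset of $T$.*
2. *The functions $1,\ell_\nu,\ell_{\varphi\nu},\dots,\ell_{\varphi^n\nu}$ on $T$ are linearly independent.*

**Example 2.4.** Theorem 2.1 applies to the group generated by any two independent pseudo-Anosov maps, and so to all non-elementary convex cocompact groups and Veech groups. It also applies to any $S$-bundle whose monodromy is not virtually abelian. The rank two local systems on the fiber that extend to the total space after a finite base change are then not Zariski dense.

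**Remark 2.5.** Some hypothesis on $\Gamma$ is needed. The Dehn twist about $\alpha$ has a Zariski dense set of periodic points, namely those with $x(\alpha)\in2\cos(\pi\mathbb Q)\setminus\{\pm2\}$. The exceptional set is also needed, since characters with finite image have finite orbits. We do not determine this set. In particular we make no claim about an individual level set of the boundary traces.

Green functions are constructed in §3. In §4 we parametrize representations by means of the flat structure of $\varphi$. The length of the stable lamination of $\varphi$ is expanded in these parameters in §5, and Theorem 2.3 is proved in §6. The arithmetic argument is given in §7. The letters $c,C$ denote positive constants that may change from line to line.

## 3. Green Functions

Let $K$ be either $\mathbb C$ or a complete non-archimedean field, and put $\delta=1$ or $\delta=0$ accordingly. We use the operator norm of the Hermitian norm or of the maximum norm on $K^2$. Then $\log\|A^{-1}B\|$ is half of a distance in hyperbolic $3$-space or in a tree, so it is a $\delta$-hyperbolic pseudometric on $SL_2(K)$. The *defect* of a pair $(A,B)$ is $\log\|A\|+\log\|B\|-\log\|AB\|$.

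The following standard lemma is a coarse form of the avalanche principle [GS].

**Lemma 3.1.** *If consecutive pairs in $A_1,\dots,A_m$ have defect at most $\kappa$, and $\log\|A_i\|>\kappa+2\delta$ for all $i$, then*
$$\log\|A_1\cdots A_m\|\ge\sum_i(\log\|A_i\|-\kappa-2\delta).$$

*Proof.* Put $x_i=A_1\cdots A_i$. The Gromov products $(x_{i-1}|x_{i+1})_{x_i}$ are at most $\kappa/2$. If $(x_0|x_i)_{x_{i-1}}\le\kappa/2+\delta$, then $(x_0|x_{i-1})_{x_i}>\kappa/2+\delta$, and hyperbolicity gives $(x_0|x_{i+1})_{x_i}\le\kappa/2+\delta$. The lemma follows by induction. □

Choose an initial segment $J$ of a stable separatrix of $\psi$, ending at the point where some unstable separatrix first meets it. The first return of the unstable foliation to $J$ cuts $Y$ into finitely many rectangles, which form a Markov partition [FLP]. Closing up their core leaves along $J$ gives loops $w_i\in\pi_1(Y,J)$.

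Since $\psi(J)\subset J$, each $\psi^N(w_i)$ is a word in the letters $w_j^{\pm1}$, spelled by a segment of a leaf. A pair of letters is *admissible* if it occurs consecutively along a leaf. By minimality there is $k$ such that every $\psi^k(w_i)$ contains each admissible pair or its inverse. Let $M_{ij}$ count the letters $w_j^{\pm1}$ in $\psi(w_i)$. The matrix $M$ is primitive, with Perron eigenvalue $\lambda$.

Take a subinterval of $J$ that contains no corner of a rectangle. Its return rectangles form a train track carrying the foliation. Let $\gamma$ be a simple closed curve carried by this track. Then $\gamma$ can be made transverse to the stable foliation, and all consecutive pairs in its cyclic word are admissible.

Let $r$ and $p$ be positive right and left eigenvectors of $M$. We normalize them so that $p\cdot r=1$ and the sum of the $r_i$ over the letters of $\gamma$ is $1$. For $\rho:\pi_1Y\to SL_2(K)$ put $|\rho|=\delta+\max_i\log\|\rho(w_i)\|$.

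**Proposition 3.2.** *There are constants $C>0$ and $0<\theta<1$, independent of $K$ and $\rho$, and a number $0\le G(\rho)\le C|\rho|$ with the following properties.*

1. *We have $\lambda^{-N}\log^+|\mathrm{tr}\,\rho(\psi^N\gamma)|\to G(\rho)$ and $\lambda^{-N}\log\|\rho(\psi^Nw_i)\|\to r_iG(\rho)$.*
2. *For all $N$ we have $\lambda^{-N}\log^+|\mathrm{tr}\,\rho(\psi^N\gamma)|\le C(G(\rho)+\theta^N|\rho|)$.*
3. *If $K=\mathbb C$, then $G$ is continuous and the convergence of the traces in (1) is locally uniform on $\{G>0\}$. In particular $G$ is pluriharmonic there.*

*Proof.* Let $l_N$ be the vector with entries $\log\|\rho(\psi^Nw_i)\|$. Since $l_{N+1}\le Ml_N$, the numbers $g_N=\lambda^{-N}p\cdot l_N$ decrease to a limit $G\ge0$.

Let $\kappa_N$ be the largest defect of an admissible pair under $\rho\circ\psi^N$. Every entry of $M^kl_N-l_{N+k}$ lies between $\kappa_N$ and $C\lambda^N(g_N-g_{N+k})$. With $b=\lambda^N(g_N-g_{N+2k})$ we obtain
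$$\kappa_{N+k}\le Cb,\qquad \min l_{N+k}\ge c\lambda^Ng_N-Cb.$$
So either $\lambda^Ng_N\le C(b+\delta)$, or Lemma 3.1 applies to all admissible words under $\rho\circ\psi^{N+k}$. In the second case, applying it to $\psi^m(w_i)$ and letting $m\to\infty$ gives $G\ge g_{N+k}-C\lambda^{-N}(b+\delta)$. In both cases
$$g_N-G\le C(g_N-g_{N+2k}+\delta\lambda^{-N}).$$
Equivalently, $g_{N+2k}-G\le(1-C^{-1})(g_N-G)+\delta\lambda^{-N}$. Therefore
$$0\le g_N-G\le C\theta^N|\rho|,\qquad \kappa_N\le C(\lambda\theta)^N|\rho| \tag{3.1}$$
for some $\theta\in(\lambda^{-1},1)$. This proves the continuity of $G$. It also proves (2), because $\log^+|\mathrm{tr}\,\rho(\psi^N\gamma)|\le C\lambda^Ng_N+\delta$.

The entries of $M^ml_N-l_{N+m}$ lie between $0$ and $C\lambda^{N+m}(g_N-G)$. Hence the Perron–Frobenius theorem gives $\lambda^{-N}l_N\to Gr$, uniformly for bounded $|\rho|$.

If $G=0$, the first limit in (1) follows from (2). If $G>0$ and $N$ is large, then by (3.1) Lemma 3.1 applies to all powers of $\gamma$ under $\rho\circ\psi^N$. The logarithm of the spectral radius of $\rho(\psi^N\gamma)$ is thus $\lambda^N(G+o(1))$, locally uniformly. This proves (1) and (3). □

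Signs play no role here, so the proposition also holds for representations into $PSL_2(\mathbb C)$. On $T$ we have $G(x\circ\varphi^j)=\frac12\ell_{\varphi^j\nu}(x)$.

If $\rho$ is defined over a number field, then $|\rho|=0$ at all but finitely many places. So $\hat h$ exists and is the weighted sum of the local functions $G$.

## 4. Separatrices and Representations

Collapse the boundary curves of $Y$ to punctures, and give $Y$ the flat structure in which $\varphi$ stretches horizontally and contracts vertically by $\mu$. Let $\Sigma$ consist of the punctures and the interior singular points. The cone angle at $p\in\Sigma$ is $m_p\pi$. No saddle connection is horizontal or vertical.

We build representations by inserting unipotent jumps along the horizontal separatrices. This is the non-abelianization of Gaiotto, Moore and Neitzke [GMN]. For dense separatrices it was developed by Fenyes [Fe] as an approach to the shear coordinates of Thurston and Bonahon [Bo]; see also [BA]. We prove the properties that we need.

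Let $Y^\flat$ be the real blow-up at $\Sigma$. For each horizontal separatrix $\sigma$ place a base point $b_\sigma\in\partial Y^\flat$ just clockwise of its origin. A *sector arc* is the counterclockwise boundary arc from one base point to the next. Let $\Pi$ be the fundamental groupoid on these base points, with paths composed from left to right.

For $\alpha\in\Pi$, transport along $\alpha$ the outward direction of its initial separatrix, and call this direction *right*. Put $\varepsilon(\alpha)=1$ if it agrees with the outward direction of the final separatrix, and $\varepsilon(\alpha)=-1$ otherwise. Let $\mathcal H$ be the real vector space of cocycles
$$u(\alpha\alpha')=u(\alpha)+\varepsilon(\alpha)u(\alpha').$$
If $Y$ has genus $g$, then $\Pi$ is free on
$$-\chi(Y^\flat)+\sum_p m_p=6g-6+3|\Sigma|$$
generators, and this number is $\dim\mathcal H$.

Let $H\subset\mathcal H$ consist of the cocycles vanishing on the sector arcs. Since $\varphi$ fixes these arcs, $u\circ\varphi-u\in H$ for every $u$. The horizontal and vertical displacements are cocycles $\xi,\eta\in H$, with
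$$\xi\circ\varphi=\mu\xi,\qquad\eta\circ\varphi=\mu^{-1}\eta.$$

We regard a segment as an element of $\Pi$ by joining its ends to base points with arcs of bounded length. The two foliations are uniquely ergodic on each component of the orientation double cover [FLP]. Hence there are linear forms $\beta_\pm$ such that
$$u(\alpha)=\beta_\pm(u)\,t+o(t) \tag{4.1}$$
uniformly over segments $\alpha$ of length $t$ going horizontally to the right ($+$) or vertically upward ($-$). In particular $\beta_+(\xi)=1$, $\beta_+(\eta)=0$ and $\beta_+(u\circ\varphi)=\mu\beta_+(u)$.

For $u\in\mathcal H_{\mathbb C}$ define $e_u:\Pi\to PSL_2(\mathbb C)$ by
$$e_u(\alpha)=\begin{pmatrix}e^{u(\alpha)}&0\\0&e^{-u(\alpha)}\end{pmatrix}\begin{pmatrix}0&1\\-1&0\end{pmatrix}^{(1-\varepsilon(\alpha))/2}.$$
Represent $\alpha$ by a polygonal path in general position. For each crossing $x$ with a horizontal separatrix, let $\alpha_x$ follow $\alpha$ up to $x$ and then follow the separatrix back to its base point. With $E=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, put
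$$\rho_u(\alpha)=\Bigl(\prod_x e_u(\alpha_x)(1\pm E)e_u(\alpha_x)^{-1}\Bigr)e_u(\alpha). \tag{4.2}$$
The product is ordered along $\alpha$, and the sign is $+$ for crossings that are counterclockwise around the origin of the separatrix. At an upward crossing the factor is
$$\begin{pmatrix}1&e^{2u(\alpha_x)}\\0&1\end{pmatrix}\quad\text{or}\quad\begin{pmatrix}1&0\\e^{-2u(\alpha_x)}&1\end{pmatrix}, \tag{4.3}$$
according as the separatrix arrives from the left or from the right.

**Lemma 4.1.** *On $\{\mathrm{Re}\,\beta_+>0\}$, formula (4.2) defines a holomorphic family of representations of $\Pi$, and $\rho_{u\circ\varphi}=\rho_u\circ\varphi$.*

*Proof.* A fixed path has $O(1+t)$ crossings within distance $t$ of the origins of the separatrices. By (4.1) a jump at distance $t$ has size $\exp(-2t\,\mathrm{Re}\,\beta_+(u)+o(t))$. So the product converges absolutely and locally uniformly.

Cut all separatrices at length $t$. The resulting finite product changes under a homotopy only when the path passes over a cut end. A fixed polygonal homotopy does so a bounded number of times, and each change tends to $0$ as $t\to\infty$. Multiplicativity and equivariance are clear from (4.2). □

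A sector arc $\alpha$ has holonomy
$$B=\begin{pmatrix}\kappa&-\kappa^{-1}\\ \kappa&0\end{pmatrix},\qquad\kappa=e^{-u(\alpha)}.$$
Define $U_{-1}=0$, $U_0=1$ and $U_{k+1}=\kappa U_k-U_{k-1}$. Then for $k\ge1$,
$$B^k=\begin{pmatrix}U_k&-U_{k-1}/\kappa\\ \kappa U_{k-1}&-U_{k-2}\end{pmatrix},\qquad B^{k-1}(1+E)=\begin{pmatrix}U_{k-1}&U_k/\kappa\\ \kappa U_{k-2}&U_{k-1}\end{pmatrix}. \tag{4.4}$$

Choose $u_0\in\mathcal H$ so that all sector arcs at $p$ have $\kappa=2\cos(\pi/m_p)$ if $p$ is interior, and $\kappa=2\cosh(1/m_p)$ if $p$ is a puncture. A coboundary $u_0(\alpha)=a_p-\varepsilon(\alpha)a_{p'}$, for $\alpha$ running from $p$ to $p'$, does this. Then $u_0$ satisfies the following condition:

> (∗) The holonomy around every interior singular point is trivial, and the holonomies around paired punctures have equal squared traces.

Under (∗), $\rho_u$ is a representation of $\pi_1Y$.

**Lemma 4.2.** *Near $u_0+H$, the real solutions of (∗) form an $n$-dimensional manifold $H+V\cong H\times V$, where $V$ is a small real analytic ball through $u_0$.*

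*Proof.* The condition depends only on $u$ modulo $H$. We check that its equations are independent at $u_0$.

Adding a coboundary supported at $b_\sigma$ rescales the jump across $\sigma$ and affects the holonomy around no other point of $\Sigma$. At an interior point $p$, the resulting derivatives are nonzero multiples of $B^kEB^{-k}$ for $0\le k<m_p$. By (4.4) these nilpotent matrices have distinct kernels. As $m_p\ge3$, they span $\mathfrak{sl}_2$. At a puncture, varying $a_p$ changes the trace to first order. Subtracting the number of equations from $\dim\mathcal H$ leaves $n$. □

Put $\Omega=(H+V)\cap\{\beta_+>0\}$. This set is connected and $\varphi$-invariant.

We recall that a nontrivial non-peripheral loop has a flat geodesic representative which is a chain of saddle connections [DLR]. At an interior singular point it makes an angle at least $\pi$ on both sides. At a puncture it winds through an angle at least $\pi$.

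**Lemma 4.3.** *For $u\in\Omega$, the representation $\rho_u$ is the holonomy of a point of $T$, up to orientation.*

*Proof.* First let $u\in\Omega_0=\Omega\cap(u_0+H)$. Peripheral elements are hyperbolic by the choice of $\kappa$. For any other nontrivial element take a chain as above, and on each saddle connection choose the direction "right" so that the path moves upward.

By (4.3) each saddle connection contributes a matrix with positive entries, because separatrices arriving from either side are dense. At a vertex the path crosses $k\ge1$ separatrices, with $k<m_p$ if $p$ is interior. Up to positive diagonal factors it contributes $B^{k-1}(1+E)$, or the transpose of this matrix for a clockwise turn. These matrices are non-negative by (4.4). The product has positive entries and determinant $1$, so it is hyperbolic.

Thus $\rho_u$ is faithful and purely hyperbolic, hence discrete and convex cocompact. Its convex core $Y'$ is homotopy equivalent to $Y$. Suppose that $Y$ has boundary. The finite set of boundary classes of $Y'$ is constant on the connected $\varphi$-invariant set $\Omega_0$, so it is $\varphi$-invariant. As $\varphi$ is pseudo-Anosov, it consists of boundary classes of $Y$. These classes satisfy a homological relation, so all boundary classes of $Y$ occur. Hence, with or without boundary, Nielsen's theorem shows that the homotopy equivalence is homotopic to a homeomorphism.

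Finally, holonomies of hyperbolic structures on $Y$ form an open and closed set among real representations with hyperbolic boundary holonomy [Go]. As $V$ is small, the assertion extends from $\Omega_0$ to $\Omega$. □

From now on we write $G(u)$ for $G(\rho_u)$, and $G_j(u)=G(u\circ\varphi^j)$ for $j\in\mathbb Z$. These functions are positive and real analytic on $\Omega$.

## 5. Length of the Vertical Foliation

Let $G_-$ be the Green function of $\varphi^{-1}$. On $\Omega$ it is a positive multiple of the length of the vertical foliation. We show in this section that the Fourier coefficients of this one function determine $u$ up to finite ambiguity.

Let $I$ be an upward vertical segment. An *excursion* in $I$ is a closed subinterval $k=[x,y]$ such that a separatrix arrives at $x$ from the left and another arrives at $y$ from the right. We also write $k$ for the path $\alpha_x^{-1}\alpha_y\in\Pi$, which moves right, then up, then right. Its *bidegree* is
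$$d(k)=(d_1,d_2)=(\xi(k),|\eta(k)|),\qquad d_1,d_2>0,$$
and we put $|d|=d_1+d_2$. Only finitely many homotopy classes have $|d|$ below a given bound. By (4.3) the upper left entry of the product of the jumps along $I$ is
$$\Xi_I=\sum_{\{k_1,\dots,k_m\}}e^{-2u(k_1)}\cdots e^{-2u(k_m)}, \tag{5.1}$$
summed over finite sets of disjoint excursions, the empty set included.

We use the cluster expansion of Kotecký and Preiss [KP], in the form of [Ue, Theorem 1]. Suppose that weights $z(k)$ and a function $a\ge0$ satisfy
$$\sum_k|z(k)|e^{a(k)}<\infty,\qquad\sum_{k'\cap k\ne\emptyset}|z(k')|e^{a(k')}\le a(k)\quad\text{for all }k. \tag{5.2}$$
Then the logarithm of the sum over disjoint families equals its formal power series in the weights. This series is a sum over *clusters*, that is, finite multisets of intervals with connected union. The coefficient of a cluster depends only on its intersection pattern, and is $1$ for a single interval. The absolute values of all terms add up to at most $\sum|z(k)|e^{a(k)}$.

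Take $z(k)=e^{-2u(k)}$. Add up the terms of $\log\Xi_I$ of total bidegree $d$, and divide by $|I|$. By unique ergodicity the result has a limit $Q_d(u)$ as $|I|\to\infty$. It is a Laurent polynomial on the torus
$$\mathbb T=\mathcal H_{\mathbb C}/2\pi i\,\mathcal H_{\mathbb Z}.$$
Since $\varphi$ maps excursions to excursions,
$$Q_{(\mu d_1,d_2/\mu)}(u)=\mu\,Q_d(u\circ\varphi). \tag{5.3}$$

The lower right entry of the product is a similar sum over *descending* excursions, whose paths move right, down, right. It gives Laurent polynomials $Q'_d$.

**Lemma 5.1.** *There is $c_0>0$ with the following property. For $u$ in a bounded subset of $H+V$ and all sufficiently large $s,t$,*
$$c_0\,G_-(u+s\xi+t\eta)=\beta_-(u+s\xi+t\eta)+\sum_dQ_d(u)e^{-2sd_1-2td_2}.$$
*The series converges absolutely and uniformly on a complex neighborhood. The same holds with $\eta,\beta_-,Q_d$ replaced by $-\eta,-\beta_-,Q'_d$.*

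*Proof.* Apply Proposition 3.2 (1) to $\varphi^{-1}$. At a point of $\Omega$ it shows that $c_0G_-$ is the limit of $|I|^{-1}\log\|\rho(I)\|$ along a sequence of vertical segments. By (4.3) and minimality, a vertical segment of unit length contributes a matrix whose entries lie in a fixed compact subset of $(0,\infty)$. So we may replace the norm by the upper left entry, and
$$c_0G_-=\beta_-+\lim|I|^{-1}\log\Xi_I.$$

At $u+s\xi+t\eta$ the weight of $k$ has modulus at most $\exp(C|d|-2sd_1-2td_2)$. The number of excursions with $|d|\le R$ that start in a given unit interval is $O(R^3)$, and $|d|$ is bounded away from $0$. Hence (5.2) holds with $a(k)=1+d_2(k)$ for large $s,t$, and its first sum is $O(|I|)$. After increasing $s,t$ by $1$, the tails of the normalized series are uniformly small. We can then pass to the limit term by term. The descending case is identical. □

**Lemma 5.2.** *Let $u_1\in\mathcal H$ be real. Only finitely many points of $\mathbb T$ give the same values as $u_1$ to all the $Q_d$ and $Q'_d$.*

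*Proof.* Otherwise these points contain a closed irreducible algebraic curve. At each puncture of its normalization, with local parameter $\tau$, we have
$$e^{u(\alpha)}=c(\alpha)\,\tau^{-\zeta(\alpha)}(1+O(\tau)),\qquad c(\alpha)\ne0,$$
for a cocycle $\zeta\in\mathcal H_{\mathbb Z}$. The sum of the $\zeta$ over the punctures is zero, and they are not all zero. We show in three steps that every $\zeta$ vanishes.

*Step 1: $\beta_\pm(\zeta)=0$.* Let $d$ be the bidegree of an excursion with minimal $|d|$. Only single excursions contribute to $Q_d$, so its coefficients are positive. By (5.3), each $Q_d(u\circ\varphi^j)$ is constant on the curve, and the constant is positive because $u_1$ is real.

The monomials of this polynomial vanish at a puncture to order $2\zeta(\varphi^jk)$. By (4.1),
$$\zeta(\varphi^jk)=\mu^jd_1\beta_+(\zeta)+o(\mu^j)\qquad(j\to+\infty).$$
Thus $\beta_+(\zeta)>0$ is impossible. Summing over the punctures gives $\beta_+(\zeta)=0$. Letting $j\to-\infty$ gives $\beta_-(\zeta)=0$ in the same way.

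*Step 2: $\zeta(k)=0$ for every excursion of either kind.* Fix a puncture, and let $o_k=-2\zeta(k)$ be the pole order of the weight of $k$. Suppose that $o_k>0$ for some excursion in (5.1).

Choose $\vartheta>0$ outside the countable field generated by all bidegrees. By Step 1 and (4.1), $o_k/|d(k)|\to0$ as $|d(k)|\to\infty$. So the ratio $o_k/(d_1+\vartheta d_2)$ has a positive maximum, attained on finitely many homotopy classes. Call these excursions *extremal*. By the choice of $\vartheta$ there is a single vector $d^0$ with $d(k)=o_kd^0$ for all extremal $k$.

Let $\Xi^0_I(q)$ be the sum (5.1) restricted to extremal excursions, with weights $c(k)^{-2}q^{o_k}$. A cluster of total bidegree $jd^0$ has pole order at most $j$, with equality exactly when all its members are extremal. Hence the coefficient of $\tau^{-j}$ in $Q_{jd^0}$ is the limit of the coefficient of $q^j$ in $|I|^{-1}\log\Xi^0_I$. Since $Q_{jd^0}$ is constant on the curve,
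$$|I|^{-1}\log\Xi^0_I(q)\longrightarrow0\quad\text{coefficientwise}. \tag{5.4}$$

Suppose that extremal excursions $[x,y]$ and $[x',y']$ meet. Then $[x,y']$ and $[x',y]$ are excursions with the same total bidegree and the same total pole order. So both are extremal. It follows that every connected component of the union of the extremal excursions in $I$ is itself an extremal excursion. In particular these components have bounded length.

Now $\Xi^0_I$ is a product of one polynomial for each component, and these polynomials belong to a finite list $R_1,\dots,R_m$. Each has constant term $1$. Each is nonconstant: the degree of a disjoint family is proportional to its total length, so the component itself gives the only term of top degree.

An excursion persists under small horizontal translations. By minimality the number of components is therefore at least $c|I|$ for long $I$. Along a subsequence, (5.4) gives
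$$\sum_if_i\log R_i=0$$
with frequencies $f_i\ge0$ that are not all zero. This is impossible, because the rational function $\sum f_iR_i'/R_i$ is asymptotic to $(\sum f_i\deg R_i)/q$ at infinity.

Hence $\zeta(k)\ge0$ at every puncture, and summing over the punctures gives $\zeta(k)=0$. The polynomials $Q'_d$ give the same conclusion for descending excursions.

*Step 3: $\zeta=0$.* The flat surface has a triangulation with vertex set $\Sigma$ whose edges are diagonals of immersed singularity-free rectangles with horizontal and vertical sides. This is its $L^\infty$-Delaunay triangulation [Gu]. Attach each end of an edge to the base point of the nearest horizontal separatrix. The edge is then homotopic to an excursion of one of the two kinds, so $\zeta$ vanishes on it.

Every sector contains one vertical direction, which lies in a corner of some triangle. The boundary of that triangle expresses the sector arc as a product of three edges. Edges and sector arcs generate $\Pi$, so $\zeta=0$. □

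Let $V_{\mathbb C}$ be a small complexification of $V$.

**Proposition 5.3.** *Let $\Theta$ be a holomorphic vector field on $H_{\mathbb C}\times V_{\mathbb C}$ that is invariant under translation along $\xi$ and $\eta$. If $\Theta G_j=0$ on $\Omega$ for all $j\in\mathbb Z$, then $\Theta=0$.*

*Proof.* Since $\varphi$ and $\psi$ are independent, $\mu^{-j}\varphi^{-j}\nu$ converges to a positive multiple of the vertical foliation as $j\to+\infty$ [FLP]. Length is jointly continuous in the lamination and the metric [Ke]. So $\mu^{-j}G_{-j}\to cG_-$ locally uniformly on $\Omega$, and $\Theta G_-=0$.

Apply $\Theta$ to the expansions of Lemma 5.1. By translation invariance and uniqueness of Dirichlet series, $\Theta Q_d=\Theta Q'_d=0$ for all $d$. By Lemma 5.2 the integral curve of $\Theta$ through any real point is constant. Hence $\Theta=0$. □

## 6. Contraction at Infinity

The map $\varphi$ pushes a conical neighborhood of the ray $\mathbb R_+\xi$ to infinity. For the four-holed sphere this corresponds to the superattracting point at infinity described by Iwasaki and Uehara [IU]. We use this contraction to produce the translation invariance required in Proposition 5.3. Write $u=y+v$ with $y\in H_{\mathbb C}$ and $v\in V_{\mathbb C}$.

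**Lemma 6.1.** *After shrinking $V$, there are an open convex cone $\mathcal C\subset H$ containing $\xi$ and a number $R$ such that*
$$0<G\le C\|\mathrm{Re}\,y\|\quad\text{on the tube}\quad\mathcal U=\{\mathrm{Re}\,y\in R\xi+\mathcal C\}\times V_{\mathbb C}.$$

*Proof.* Suppose that $\|\mathrm{Re}\,u-s\xi\|\le bs$, with $b$ small and $s\ge1$. Along a fixed loop, a jump at distance $t$ from the origin of its separatrix has size at most $e^{Cs-st}$. Hence $|\rho_u|\le Cs$, with $C$ independent of $b$. This gives the upper bound.

Fix $N$ and represent $\psi^N\gamma$ by a geodesic chain of saddle connections $a_i$, each attached to the nearest horizontal separatrices. As $\nu$ has positive intersection number with the vertical foliation, $\sum\xi(a_i)\ge c\lambda^N$.

The interior crossings of $a_i$ occur at distances $t$ bounded away from $0$. Expand (4.2) for $a_i$. The term without jumps is $e_u(a_i)=e^{u(a_i)}(E+o(1))$. Since $a_i$ moves to the right, a term with jumps at distances $t_1,\dots,t_m$ has size at most
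$$|e^{u(a_i)}|\exp\bigl(-(2-C_Nb)\,s\,(t_1+\dots+t_m)\bigr).$$
So for $b$ small in terms of $N$ we have $\rho_u(a_i)=e^{u(a_i)}(E+o(1))$ as $s\to\infty$. Possible factors $1\pm E$ at the ends do not alter this.

It follows that
$$\mathrm{tr}\,\rho_u(\psi^N\gamma)=\pm\, e^{\sum u(a_i)}\Bigl(\prod_i(B_i)_{21}+o(1)\Bigr),$$
where $B_i$ is the holonomy of the turn from $a_i$ to $a_{i+1}$. It depends only on $v$. At $v=u_0$ it equals $B^{\pm k}$ with $k\ge1$, and with $k<m_p$ at an interior point. By (4.4), $(B_i)_{21}\ne0$ on a small $V_{\mathbb C}$.

Proposition 3.2 (2) now gives $G\ge(c-C\theta^N)s$ for large $s$, with $c,C$ independent of $N$. Choose first $N$, then $b$ and $V$, and finally $R$. □

Thus $G$ is pluriharmonic on $\mathcal U$, and it is periodic under $2\pi iH_{\mathbb Z}$. The holomorphic form $\omega=\partial G$ has a Fourier expansion
$$\omega=\sum_m\omega_m(v)\,e^{-m(y)},\qquad m\in H_{\mathbb Z}^*, \tag{6.1}$$
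where each $\omega_m$ is a combination of $dy$ and $dv$. By Cauchy's estimates $\omega$ grows at most linearly on a slightly smaller tube. Hence only those $m$ that are non-negative on $\mathcal C$ occur. In particular $m(\xi)>0$ unless $m=0$, and only finitely many terms have $m(\xi)$ below any given bound.

**Lemma 6.2.** *Let $K$ be a field with a real valuation $\mathrm{ord}$ and an automorphism that multiplies $\mathrm{ord}$ by a constant $a\ne1$. Let $K_0$ be an invariant subfield of the valuation ring that maps onto the residue field. Let $\Phi$ be a semilinear bijection of $K^n$ preserving $K_0^n$. Then every subspace $W\subset K^n$ with $\Phi W=W$ is defined over $K_0$.*

*Proof.* Let $\mathcal O$ be the valuation ring, and let $W_0\subset K_0^n$ be the reduction of $W\cap\mathcal O^n$. It is $\Phi$-invariant and has the same dimension as $W$. In a basis of $K_0^n$ adapted to $W_0$, the space $W$ is the graph of a matrix whose entries have positive order.

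The least of these orders is the least order of the image of a vector of $W\cap\mathcal O^n$ in $K^n/(W_0\otimes K)$. Applying $\Phi$ shows that it equals $a$ times itself. So it is infinite, and $W=W_0\otimes K$. □

**Proof of Theorem 2.3.** Consider the formal series $\sum f_m(v)e^{-m(y)}$, with $f_m$ holomorphic on $V_{\mathbb C}$, in which only finitely many terms have $m(\xi)$ below any given bound. They form an integral domain. Its fraction field $K$ carries the valuation $\min m(\xi)$, which $\varphi$ multiplies by $\mu$.

Let $K_1$ be the fraction field of the finite sums with $m(\xi)=0$, and $K_2$ that of the finite sums with $m(\xi)=m(\eta)=0$. Then $K_1$ is the residue field of $K$. Moreover $K_2$ is the residue field of $K_1$ for the valuation $\min m(\eta)$, which $\varphi$ multiplies by $\mu^{-1}$.

Identify formal $1$-forms with $K^n$ by the basis $dy,dv$, and let $\Phi$ be pull-back by $\varphi$. The map $\varphi$ sends $(y,v)$ to $(y\circ\varphi+v\circ\varphi-v,\ v)$, so its Jacobian matrix depends only on $v$. Thus $\Phi$ preserves $K_1^n$ and $K_2^n$. The series $\Phi^j\omega$ is the Fourier expansion of $\partial G_j$ on $\varphi^{-j}\mathcal U$, and this set contains $u_0+s\xi$ for large $s$.

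Suppose that (1) fails. By analyticity and Lemma 4.3, $dG_0\wedge\dots\wedge dG_{n-1}=0$ on $\Omega$. So $\omega,\Phi\omega,\dots,\Phi^{n-1}\omega$ are linearly dependent over $K$. Their span $W$ is then a proper subspace with $\Phi W=W$. Applying Lemma 6.2 twice shows that $W$ is defined over $K_2$.

Hence $W$ is annihilated by a nonzero vector field $\Theta$ whose coefficients are finite sums with $m(\xi)=m(\eta)=0$. This field is invariant under translation along $\xi$ and $\eta$. For each $j\in\mathbb Z$ we have $\Theta G_j=0$ on a nonempty open subset of $\Omega$, and therefore on all of $\Omega$. This contradicts Proposition 5.3 and proves (1).

Suppose that (2) fails, so that $\sum a_j\Phi^j\omega=0$ with constants $a_j$ not all zero. Let $\omega'$ be the sum of the terms of (6.1) with $m\ne0$. Then $\sum a_j\Phi^j\omega'=0$ as well. If $\omega'\ne0$, the forms $\Phi^j\omega'$ have distinct orders, which is impossible. So $\omega'=0$.

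The derivative of $G$ in the direction $\eta$ is then independent of $y$, on $\mathcal U$ and hence on $\Omega$. But $G$ is positive on each whole line $u+\mathbb R\eta\subset\Omega$, so this derivative vanishes. As $\eta\circ\varphi=\mu^{-1}\eta$, the constant vector field $\eta$ kills every $G_j$. This again contradicts Proposition 5.3. □

## 7. Heights and Finite Orbits

We now return to $X$. For large $N$ put $D=\lambda^N$ and
$$f_N=(f_{0,N},\dots,f_{n,N}):X\to\mathbb A^{n+1},\qquad f_{j,N}(x)=\pm\,x(\varphi^j\psi^N\gamma).$$
The curves have word length $O(D)$, so the $f_{j,N}$ are polynomials over $\mathbb Q$ of degree $O(D)$ in the trace coordinates.

Choose a point of $T$ at which $X$ is smooth and Theorem 2.3 (1) holds. Choose the signs so that the $f_{j,N}$ are positive there. By Proposition 3.2 (3), on a small complex ball $U\subset X$ around this point we have
$$f_N=\exp(DF_N),\qquad F_N\to F=(F_0,\dots,F_n)\quad\text{uniformly}, \tag{7.1}$$
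where $F$ is holomorphic and $F_j=\frac12\ell_{\varphi^j\nu}$ on $T$. We may assume that $(F_0,\dots,F_{n-1})$ is a chart on $U$. By Theorem 2.3 (2), $F(U)$ lies in no affine hyperplane.

Write $\hat H(x)=\sum_{j=0}^n\hat h(x\circ\varphi^j)$. Choose a subvariety of $\mathrm{Hom}(\pi_1Y,SL_2)$ that dominates $X$ and is generically finite over it. It shows that every algebraic point $x$ of a dense open subset of $X$ is the character of a representation of height $O(h(x)+1)$. Summing Proposition 3.2 (2) over all places gives, on this subset,
$$h(f_N(x))\le CD\bigl(\hat H(x)+\theta^N(h(x)+1)\bigr). \tag{7.2}$$
We prove two lower bounds for the left side. The constants $c,C$ do not depend on $N$, but the exceptional sets may.

**Lemma 7.1.** *For large $N$ there is a constant $C_N$ such that $h(f_N(x))\ge cD\,h(x)-C_N$ outside a proper closed subset of $X$.*

*Proof.* By (7.1) the first $n$ components of $F_N$ cover a ball independent of $N$. So the map $[1:f_{0,N}:\dots:f_{n-1,N}]$ to $\mathbb P^n$ has degree at least $cD^n$.

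On a projective model of $X$, let $L$ and $A$ be the pull-backs of the hyperplane classes under this map and under the trace coordinates. Both are nef, and
$$L^n\ge cD^n,\qquad L^{n-1}\cdot A\le CD^{n-1}.$$
Siu's criterion [La, Theorem 2.2.15] says that $L-tA$ is big when $L^n>nt\,L^{n-1}\cdot A$. This allows a rational $t\ge cD$. The height of a big divisor is bounded below outside a proper closed subset, and the lemma follows. □

For the second bound we use Zhang's inequality on successive minima [Zh], in its form for hypersurfaces of tori [DP]. Let $W\subset\mathbb G_m^{n+1}$ be a geometrically irreducible hypersurface, defined by a primitive irreducible integer polynomial $P$ with logarithmic Mahler measure $m(P)$. Then for any
$$b<\frac{m(P)}{(n+1)\deg P}, \tag{7.3}$$
the points of $W$ of height at most $b$ are not Zariski dense.

**Lemma 7.2.** *For large $N$ we have $h(f_N(x))\ge cD$ outside a proper closed subset of $X$.*

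*Proof.* Let $W=\{P=0\}$ be the closure of $f_N(X)$, and let $e$ be the degree of $X\to W$. Bézout's theorem gives $\deg P\le CD^n/e$. By (7.3) it suffices to prove that
$$m(P)\ge cD^{n+1}/e.$$

Let $\chi(x)$ be the holomorphic covector annihilating the image of $dF_x$, normalized to have last coordinate $1$. The map $\mathrm{Re}\,F:U\to\mathbb R^{n+1}$ is a submersion wherever $\chi$ is not real. If $\chi$ were real on an open set, it would be constant and $F(U)$ would lie in an affine hyperplane.

Similarly, suppose that $\chi\cdot\mathrm{Re}\,F=0$ on an open set. Polarization gives $\chi(x)\cdot(F(x)+\overline{F(x')})=0$ for all $x,x'$. Fixing $x$, we again find $F(U)$ in an affine hyperplane.

So there is a nonempty open set on which $\mathrm{Re}\,F$ is a submersion and $\chi\cdot\mathrm{Re}\,F\ne0$. In it we choose $x_0$ with $\mathrm{Re}\,F(x_0)=z_0a$, where $z_0>0$ and $a\in\mathbb Z^{n+1}$ is primitive. Then
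$$\Psi(x,z)=F(x)-za$$
is a local biholomorphism at $(x_0,z_0)$, and $\Psi(x_0,z_0)$ is purely imaginary. Fix a small neighborhood of $(x_0,z_0)$ on which $\mathrm{Re}\,z>z_0/2$. For large $N$, its image under $F_N(x)-za$ contains a fixed ball centered at $\Psi(x_0,z_0)$.

Let $\zeta$ be a point of the unit torus $(S^1)^{n+1}$. The ball contains at least $cD^{n+1}$ points $w$ with $e^{Dw}=\zeta$. They give as many solutions $(x,z)$ of
$$f_N(x)=\zeta\,t^a,\qquad t=e^{Dz},\qquad t^a=(t^{a_0},\dots,t^{a_n}).$$
The point $x$ determines $t$, and $t$ determines $z$ up to $O(D)$ choices. Hence at least $cD^n$ distinct points $x$ occur.

The points of $W$ with more than $e$ preimages lie in a subvariety of codimension two in $\mathbb G_m^{n+1}$. For almost every $\zeta$ the curve $t\mapsto\zeta t^a$ avoids it. For such $\zeta$, the Laurent polynomial $P(\zeta t^a)$ has at least $cD^n/e$ roots with $\log|t|\ge Dz_0/2$.

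Let $P_a(\zeta)$ be the leading coefficient of $P(\zeta t^a)$ in $t$. It is a nonzero integer polynomial, so $m(P_a)\ge0$. Jensen's formula, averaged over $\zeta$, gives
$$m(P)=m(P_a)+\int\sum_{P(\zeta t^a)=0}\log^+|t|\;d\zeta\ \ge\ cD^{n+1}/e.$$
This proves the lemma. □

**Proof of Theorem 2.2.** Combine (7.2) with Lemma 7.1 for one value of $N$ so large that $C\theta^N<c/2$. Outside a proper closed subset this gives
$$h(x)+1\le C(\hat H(x)+1). \tag{7.4}$$
Insert (7.4) in (7.2) and use Lemma 7.2. For every large $N$ we get
$$c\le C\hat H(x)+C\theta^N$$
outside a proper closed subset. A second choice of $N$ yields $\hat H(x)\ge c$. Together with (7.4) this is the required inequality. □

**Proof of Theorem 2.1.** By the structure theory of subgroups of mapping class groups [Iv], a subgroup that is not virtually abelian has a finite index subgroup with the following property. It preserves a piece $Y$ of the complement of a possibly empty multicurve, and its restriction to $Y$ contains two independent pseudo-Anosov maps. Take suitable powers of these as $\varphi$ and $\psi$, and let $Z\subset X$ be given by Theorem 2.2.

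If $x\in X(S)(\overline{\mathbb Q})$ has a finite $\Gamma$-orbit, then the numbers $x(\varphi^j\psi^N\gamma)$ take finitely many values. So $\hat H(x|_Y)=0$, and $x$ lies in the preimage $Z'$ of $Z$. The set $Z'$ is a proper closed subset of $X(S)$, because $X(S)\to X$ is dominant.

Finally, a complex point with finite orbit lies in the fixed locus of a finite index subgroup of $\Gamma$. This locus is defined over $\mathbb Q$, so its algebraic points are Zariski dense in it. They lie in $Z'$, and hence so does the whole locus. □

## References

[Ab] M. Abboud, *Unlikely intersections problem for automorphisms of Markov surfaces*, arXiv:2401.05762.

[BA] *Betti abelianization for closed surfaces*, preprint, arXiv:2612.19268.

[BGMW] I. Biswas, S. Gupta, M. Mj and J. P. Whang, *Surface group representations in $SL_2(\mathbb C)$ with finite mapping class orbits*, Geom. Topol. 26 (2022).

[BM] S. Bronstein and A. Maret, *Tykhyy's conjecture on finite mapping class group orbits*, arXiv:2409.04379.

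[Bo] F. Bonahon, *Shearing hyperbolic surfaces, bending pleated surfaces and Thurston's symplectic form*, Ann. Fac. Sci. Toulouse Math. 5 (1996).

[CD] S. Cantat and R. Dujardin, *Finite orbits for large groups of automorphisms of projective surfaces*, arXiv:2012.01762.

[DF] R. Dujardin and C. Favre, *The dynamical Manin–Mumford problem for plane polynomial automorphisms*, J. Eur. Math. Soc. 19 (2017).

[DLR] M. Duchin, C. J. Leininger and K. Rafi, *Length spectra and degeneration of flat metrics*, Invent. Math. 182 (2010).

[DP] S. David and P. Philippon, *Minorations des hauteurs normalisées des sous-variétés des tores*, Ann. Scuola Norm. Sup. Pisa 28 (1999).

[Fe] A. Fenyes, *A dynamical perspective on shear-bend coordinates*, arXiv:1510.05757.

[FLP] A. Fathi, F. Laudenbach and V. Poénaru, *Travaux de Thurston sur les surfaces*, Astérisque 66–67 (1979).

[GMN] D. Gaiotto, G. W. Moore and A. Neitzke, *Spectral networks*, Ann. Henri Poincaré 14 (2013).

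[Go] W. M. Goldman, *Topological components of spaces of representations*, Invent. Math. 93 (1988).

[GS] M. Goldstein and W. Schlag, *Hölder continuity of the integrated density of states for quasi-periodic Schrödinger equations and averages of shifts of subharmonic functions*, Ann. of Math. 154 (2001).

[Gu] F. Guéritaud, *Veering triangulations and Cannon–Thurston maps*, J. Topol. 9 (2016).

[IU] K. Iwasaki and T. Uehara, *An ergodic study of Painlevé VI*, Math. Ann. 338 (2007).

[Iv] N. V. Ivanov, *Subgroups of Teichmüller Modular Groups*, Transl. Math. Monogr. 115, Amer. Math. Soc., 1992.

[Ke] S. P. Kerckhoff, *Earthquakes are analytic*, Comment. Math. Helv. 60 (1985).

[KP] R. Kotecký and D. Preiss, *Cluster expansion for abstract polymer models*, Comm. Math. Phys. 103 (1986).

[La] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.

[LL] A. Landesman and D. Litt, *Canonical representations of surface groups*, Ann. of Math. 199 (2024).

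[LLL] Y. H. J. Lam, A. Landesman and D. Litt, *Finite braid group orbits on $SL_2$-character varieties*, arXiv:2308.01376.

[LT] O. Lisovyy and Y. Tykhyy, *Algebraic solutions of the sixth Painlevé equation*, J. Geom. Phys. 85 (2014).

[Si] J. H. Silverman, *Rational points on K3 surfaces: a new canonical height*, Invent. Math. 105 (1991).

[Ue] D. Ueltschi, *Cluster expansions and correlation functions*, Mosc. Math. J. 4 (2004).

[Zh] S. Zhang, *Positive line bundles on arithmetic varieties*, J. Amer. Math. Soc. 8 (1995).
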